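# The singular set of a stationary solution of Liouville's equation has codimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the singular set of every stationary weak solution of $-\Delta u=e^u$ in dimension $n\ge3$ is $(n-3)$-rectifiable and has locally finite $(n-3)$-dimensional Minkowski content. Moreover $\nabla u\in L^{3,\infty}_{\rm loc}$ and $e^u\in L^{3/2,\infty}_{\rm loc}$. All the exponents are sharp. Previously the singular set was only known to have zero $\mathcal H^{n-2}$ measure, even for $n=3$. For stable solutions we obtain the same results with $10$ in place of $3$.

## 1. Introduction

Let $n\ge 3$ and let $\Omega\subset\mathbb R^n$ be open. A *weak solution* of
$$-\Delta u=e^u \tag{1.1}$$
is a distributional solution with $u\in H^1_{\rm loc}(\Omega)$ and $e^u\in L^1_{\rm loc}(\Omega)$. It is *stationary* if
$$\int \Big(\tfrac12|\nabla u|^2-e^u\Big)\operatorname{div}Y-\sum_{i,j}\partial_iY^j\,\partial_iu\,\partial_ju=0\qquad\text{for all }Y\in C_c^\infty(\Omega;\mathbb R^n). \tag{1.2}$$
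It is *stable* if $\int e^u\varphi^2\le\int|\nabla\varphi|^2$ for all $\varphi\in C_c^\infty(\Omega)$. The singular set $\operatorname{Sing}(u)$ is the complement in $\Omega$ of the largest open set on which $u$ is smooth.

### Previous results

For $n=3$, Da Lio [DL] proved that the singular set of a stationary solution has dimension at most $1$, and asked whether this is optimal. Da Lio and Hyder [DH] improved the conclusion to $\mathcal H^1(\operatorname{Sing}u)=0$. They also showed that the singularities are isolated if one *assumes* the Morrey bound
$$\sup_{x,r}\ r^{2-n}\int_{B_r(x)}|\nabla u|^2<\infty. \tag{1.3}$$

The best unconditional result is due to Fu, Wang, Wang and Wu [FWWW]. They proved small-energy regularity in all dimensions and deduced that $\mathcal H^{n-2}(\operatorname{Sing}u)=0$. They note that this gives neither a sharper dimension bound nor rectifiability. Their results on tangent limits and dimension require Morrey-type hypotheses; see also the account in [S].

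For stable solutions, the method of Crandall and Rabinowitz [CR] gives $e^u\in L^p_{\rm loc}$ for $p<5$. K. Wang [Wa] proved that $\dim_{\mathcal H}\operatorname{Sing}(u)\le n-10$. Figalli and Franceschini [FF] recently obtained bounds of both kinds for general nonlinearities.

### New results

For a solution in $B_4$ and $x\in B_1$, define the regularity scale
$$r_u(x)=\sup\{r\in(0,1]:\ r^2e^u\le1\text{ a.e. in }B_r(x)\},$$
with $\sup\emptyset=0$. By elliptic regularity, $\operatorname{Sing}(u)\cap B_1=\{r_u=0\}$. We write $B_r(A)$ for the $r$-neighbourhood of a set $A$.

**Theorem 1.1.** *Let $u$ be a stationary solution in $B_4\subset\mathbb R^n$ with $\int_{B_4}(|\nabla u|^2+e^u)\le E$. There is $C=C(n,E)$ such that the following hold for all $x\in B_1$ and $0<r\le1$.*

*(a) $r^{2-n}\int_{B_r(x)}(|\nabla u|^2+e^u)\le C$.*

*(b) $|B_r(\{y\in B_1:r_u(y)<r\})|\le Cr^3$.*

*(c) The set $\Sigma=\operatorname{Sing}(u)\cap B_1$ is $(n-3)$-rectifiable, and $\mathcal H^{n-3}(\Sigma\cap B_r(x))\le Cr^{n-3}$. If $n=3$, then $\Sigma$ has at most $C$ points.*

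*(d) $\|e^u\|_{L^{3/2,\infty}(B_1)}\le C$, and $\|\nabla^ju\|_{L^{3/j,\infty}(B_1\setminus\Sigma)}\le C(n,E,j)$ for all $j\ge1$.*

In particular, (1.3) always holds locally.

**Theorem 1.2.** *Let $n\ge10$, and let $u$ be a stable weak solution in $B_4$ with $\int_{B_4}(|\nabla u|^2+e^u)\le E$. Then Theorem 1.1 holds with $3$ replaced by $10$. In particular, $\Sigma$ is $(n-10)$-rectifiable with finite measure, $e^u\in L^{5,\infty}(B_1)$, and $\nabla u\in L^{10,\infty}(B_1)$.*

**Corollary 1.3.** *Let $u_i$ be stationary solutions in a connected open set $\Omega$ with $\sup_i\int_\Omega(|\nabla u_i|^2+e^{u_i})<\infty$. Along a subsequence, either $u_i\to-\infty$ locally uniformly, or $u_i$ converges to a stationary solution in $W^{1,p}_{\rm loc}$ for every $p<3$.*

**Corollary 1.4.** *If $n=3$, every singular point $x_0$ of a stationary solution is isolated, and $u(x)=\log(2/|x-x_0|^2)+o(1)$ as $x\to x_0$.*

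The exponents in both theorems are optimal. Indeed, on $\mathbb R^{n-d}\times\mathbb R^d$ the function $u(x',z)=\log(2(d-2)/|z|^2)$ is a stationary solution for $d=3$ and a stable solution for $d=10$.

The constant in (b) cannot depend on $\int e^u$ alone. This is shown by the solutions $\log\big(8\varepsilon^2/(\varepsilon^2+|z|^2)^2\big)$ with $z\in\mathbb R^2$.

### Method

We start from an idea of W. Wang and Z. Zhang [WZ, §1.3], developed for the rupture set of $\Delta u=u^{-p}+f$. Their monotone density tends to $-\infty$ at regular points. They nevertheless run the quantitative stratification of Naber and Valtorta [NV] by means of an alternative: at each point and scale, either the density is bounded below or the solution is regular.

The density for (1.1) also tends to $-\infty$ at regular points. In [WZ] the alternative follows from an assumed Hölder bound, and nothing comparable is available here. Our density can even stay bounded through cancellation between a large Dirichlet energy and a very negative mean of $u$. We rule this out using two facts.

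* Where the density is very negative, $e^u$ is much smaller than the square of the maximal function of $\nabla u$, up to a lower-order term (Lemma 2.4).
* No stationary solution, whatever its energy, is close to a cone with $n-2$ directions of invariance (Proposition 3.1). Hence the remaining points are too few to carry much of the mass of $e^u$.

These give the alternative, Theorem 4.3. No earlier $\varepsilon$-regularity theorem is used.

## 2. The density

In this section $u$ is stationary in $\Omega$, all balls have closure in $\Omega$, and $C$ depends only on $n$. Let $\langle g\rangle_{x,r}$ denote the mean of $g$ over $B_r(x)$. Put
$$w_{x,r}(y)=\tfrac12(r^2-|y-x|^2)_+,\qquad Z_x(y)=(y-x)\cdot\nabla u(y)+2,$$
and define the following functions of $(x,r)$:
$$H=\langle u\rangle_{x,r}+2\log r,\qquad D=\langle w_{x,r}|\nabla u|^2\rangle_{x,r},\qquad M=\langle w_{x,r}e^u\rangle_{x,r},$$
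$$\Phi=\tfrac12D-M+2H,\qquad W=\langle Z_x^2\rangle_{x,r}.$$
Stationarity and all five quantities are invariant under the rescaling $u\mapsto u(x+r\,\cdot)+2\log r$. The function $\Phi$ is an averaged density of the type introduced by Pacard [Pa]; compare [DH, §4.1].

**Lemma 2.1.** *The functions $H$ and $\Phi$ are $C^1$, and*
$$M=-\langle (y-x)\cdot\nabla u\rangle_{x,r},\qquad r\partial_r\langle u\rangle_{x,r}=-M,\qquad r\partial_rH=2-M, \tag{2.1}$$
$$r\partial_r\Phi=W,\qquad \nabla_x\Phi=\langle Z_x\nabla u\rangle_{x,r}. \tag{2.2}$$

*Proof.* Put $f=\frac12|\nabla u|^2-e^u$, so that $\Phi=\langle wf\rangle+2H$. The $C^1$ regularity follows from $u\in W^{1,1}_{\rm loc}$, $f\in L^1_{\rm loc}$ and dominated convergence. By mollification, compactly supported Lipschitz test functions are allowed in (1.1) and (1.2).

Take $x=0$. Testing (1.1) with $w$ gives the first identity in (2.1), and the other two follow.

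For $Y=wy$ we have, in $B_r$,
$$\operatorname{div}Y=(n+2)w-r^2,\qquad \sum\partial_iY^j\partial_iu\,\partial_ju=w|\nabla u|^2-(y\cdot\nabla u)^2.$$
Since $|\nabla u|^2=2f+2e^u$, identity (1.2) gives
$$r\partial_r\langle wf\rangle=\langle(r^2-nw)f\rangle=\langle(y\cdot\nabla u)^2\rangle-2M.$$
Hence $r\partial_r\Phi=\langle(y\cdot\nabla u)^2\rangle-4M+4=W$.

Finally, (1.2) with $Y=w\nu$, for constant vectors $\nu$, gives $\nabla_x\langle wf\rangle=\langle yf\rangle=\langle(y\cdot\nabla u)\nabla u\rangle$. Adding $2\nabla_xH=2\langle\nabla u\rangle$ completes the proof. ∎

Since $W(x,r)\le2^nW(x,s)$ for $r\le s\le 2r$, it follows that
$$W(x,r)\le C\big(\Phi(x,2r)-\Phi(x,r)\big). \tag{2.3}$$
We will also use the elementary facts
$$Z_x-Z_{x'}=(x'-x)\cdot\nabla u,\qquad \int_{B_r(x)}e^u\le Cr^{n-2}M(x,2r). \tag{2.4}$$

**Lemma 2.2.** *We have*
$$H(x,r)+\tfrac18\big\langle(r-|y-x|)^2|\nabla u|^2\big\rangle_{x,r}\le\tfrac12\Phi(x,r)+1.$$

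*Proof.* We suppress $x$. By (2.1) and the monotonicity of $\Phi$, for $s\le r$,
$$(s^2H(s))'+\tfrac s2D(s)=s(\Phi(s)+2)\le s(\Phi(r)+2).$$
Jensen's inequality gives $\langle u\rangle_{x,s}\le n\log(1/s)+O(1)$ as $s\to0$. Hence $\limsup_{s\to0}s^2H(s)\le0$, and integration yields
$$r^2H(r)+\tfrac12\int_0^rsD(s)\,ds\le \tfrac{r^2}2(\Phi(r)+2).$$
Since $w_{x,s}\ge\frac s2(s-|y-x|)_+$ and $s^{2-n}\ge r^{2-n}$, we have
$$sD(s)\ge\tfrac{r^2}2\big\langle(s-|y-x|)_+|\nabla u|^2\big\rangle_{x,r}.$$
Integrating this in $s$ proves the lemma. ∎

**Lemma 2.3.** *If $L\ge1$, $\Phi(x,r)\le L$ and $H(x,r)\ge-L$, then*
$$r^2\langle|\nabla u|^2\rangle_{x,r/2}\le CL,\qquad M(x,r/2)\le C\sqrt L,\qquad \big\langle|u-\langle u\rangle_{x,r}|\big\rangle_{x,r/2}\le C\sqrt L.$$

*Proof.* Take $x=0$ and $r=1$. Lemma 2.2 gives $\int_{B_1}(1-|y|)^2|\nabla u|^2\le CL$. This implies the first bound, and the second follows from (2.1). Also by (2.1),
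$$0\le\langle u\rangle_{0,1/2}-\langle u\rangle_{0,1}\le C\int_{1/2}^1\int_{B_s}|\nabla u|\,dy\,ds\le C\int_{B_1}(1-|y|)|\nabla u|\le C\sqrt L.$$
Poincaré's inequality on $B_{1/2}$ now gives the third bound. ∎

The next proof uses Hedberg's device [He] of choosing a radius in terms of the maximal function.

**Lemma 2.4.** *Let $x$ be a Lebesgue point of $u$, and let $g=\sup_{s\le r}\langle|\nabla u|\rangle_{x,s}$. Then*
$$e^{u(x)}\le e^{1+\langle u\rangle_{x,r}}+e^{2+\Phi(x,r)/2}g^2.$$

*Proof.* We may assume $g<\infty$. By (2.1), $M(x,t)\le tg$ for $t\le r$. Hence $u(x)\le\langle u\rangle_{x,s}+sg$ for all $s\le r$.

If $rg\le1$, take $s=r$. Otherwise take $s=1/g$. Then Lemma 2.2 and monotonicity give
$$u(x)\le H(x,s)+2\log g+1\le\tfrac12\Phi(x,r)+2+2\log g.\qquad ∎$$

## 3. A gap inequality

Let $0\le k\le n-3$ and $\delta>0$. We say that $u$ has a *$(k,\delta)$-gap* if
$$W(x,r)+r^2\langle|\nabla_Vu|^2\rangle_{x,r}\ge\delta \tag{3.1}$$
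for every ball with closure in $\Omega$ and every $(k+1)$-dimensional linear subspace $V$. Here $\nabla_Vu$ is the orthogonal projection of $\nabla u$ onto $V$.

The next proposition is a quantitative form of the classical Pohozaev computation in the plane (see [CL]). A cone has mass $4\pi$, whereas the Pohozaev identity requires mass $8\pi$. The angular derivative enters with a favourable sign, so no energy bound is needed.

**Proposition 3.1.** *Every stationary solution has an $(n-3,\delta)$-gap, with $\delta=\delta(n)>0$.*

*Proof.* Rescale to $B_1$. Write points as $(x',z)\in V\times\mathbb R^2$, and put $t=|z|$. Let $\varepsilon^2$ be the left side of (3.1), and assume $\varepsilon\le1$. Since $tu_t+2=Z_0-x'\cdot\nabla_Vu$,
$$\|tu_t+2\|_{L^2(B_1)}+\|\nabla_Vu\|_{L^2(B_1)}\le C\varepsilon. \tag{3.2}$$

Fix $0\le\psi\in C_c^\infty(\{|x'|<\frac12\})$ with $\int\psi\,dx'=1$. Fix a smooth nonincreasing function $\phi(t)$ that equals $1$ near $0$ and vanishes for $t\ge\frac12$. Put $\chi=2\phi+t\phi'$, so that $\chi=2$ near $0$.

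Testing (1.1) with $\psi\chi$ and using (3.2), we get
$$\int\psi\chi e^u=-2\int\psi\,\frac{\chi'}{t}+O(\varepsilon)=8\pi+O(\varepsilon). \tag{3.3}$$

Now take $Y=\psi\phi\,(0,z)$ in (1.2). Its divergence is $\psi\chi$, and we obtain
$$\int\psi\chi e^u=\int\psi\, t\phi'\Big(\tfrac12|\nabla_zu|^2-u_t^2\Big)+\int\tfrac12\psi\chi|\nabla_Vu|^2-\int\phi\,tu_t\,\nabla\psi\cdot\nabla_Vu.$$
The last two integrals are $O(\varepsilon)$ by (3.2). Since $\phi'\le0$ and $|\nabla_zu|^2\ge u_t^2$,
$$\int\psi\chi e^u\le\int\psi\,\frac{|\phi'|}{2t}(tu_t)^2+O(\varepsilon)=4\pi+O(\varepsilon).$$
Comparison with (3.3) gives $4\pi\le C(n)\varepsilon$. ∎

**Proposition 3.2.** *A stable weak solution is stationary. If $n\ge10$, it has an $(n-10,\delta)$-gap, with $\delta=\delta(n)>0$.*

*Proof.* The first statement is standard, and we recall the argument. Bounded, compactly supported $H^1$ functions are admissible in (1.1) and in the stability inequality. Let $\zeta\in C_c^\infty(\Omega)$, and put
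$$u_j=\min(u,j),\qquad I_j=\int e^{u+u_j}\zeta^2,\qquad G_j(t)=\int_{-\infty}^te^{\min(s,j)}\,ds\in[0,e^t].$$
Testing the equation with $e^{u_j}\zeta^2$ and stability with $e^{u_j/2}\zeta$ gives
$$\int e^{u_j}|\nabla u_j|^2\zeta^2=I_j+\int G_j(u)\Delta\zeta^2,\qquad I_j\le\tfrac12\int e^{u_j}|\nabla u_j|^2\zeta^2+2\int e^u|\nabla\zeta|^2.$$
So $I_j$ is bounded in $j$. Thus $e^u\in L^2_{\rm loc}$, $u\in H^2_{\rm loc}$ and $e^u\in W^{1,1}_{\rm loc}$. Multiplying (1.1) by $Y\cdot\nabla u$ and integrating by parts gives (1.2).

For the gap, argue as in Proposition 3.1 with $z\in\mathbb R^9$, so that (3.2) holds. Fix $\psi\in C_c^\infty(\{|x'|<\frac12\})$ with $\int\psi^2dx'=1$. Fix $\tau\in(0,\frac12]$ with $\tau^2\int|\nabla\psi|^2dx'\le\frac12$.

The sharp Hardy constant in $\mathbb R^9$ is $49/4<13$. Hence there is a radial $\zeta\in C_c^\infty(\{0<|z|<\tau\})$ with $\int\zeta^2|z|^{-2}dz=1$ and $\int|\nabla\zeta|^2dz\le13$. Stability gives $\int e^u\psi^2\zeta^2\le13+\frac12$. On the other hand, (1.1) and (3.2) give
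$$\int e^u\psi^2\zeta^2=-2\int_{\mathbb R^9}\nabla\zeta^2\cdot\frac z{|z|^2}\,dz+O(\varepsilon)=14+O(\varepsilon).$$
Hence $\varepsilon\ge c(n)>0$. ∎

The gap yields a pointwise version of the best-approximation estimate of [NV].

**Lemma 3.3.** *Let $u$ have a $(k,\delta)$-gap, and let $\overline{B_{3s}(x)}\subset\Omega$. There is an affine $k$-plane $\Pi$ through $x$ such that*
$$\operatorname{dist}^2(y,\Pi)\le C(n,\delta)\,s^2\big(W(x,2s)+W(y,2s)\big)\qquad\text{for all }y\in B_s(x).$$

*Proof.* If $W(x,s)>\delta/2$, any plane through $x$ works.

Otherwise, let $\lambda_1\le\dots\le\lambda_n$ be the eigenvalues of the quadratic form $q(\nu)=\langle(\nu\cdot\nabla u)^2\rangle_{x,s}$. Applying (3.1) to the span of the first $k+1$ eigenvectors gives $s^2\lambda_{k+1}\ge\delta/(2n)$. Let $\Pi$ be the plane through $x$ parallel to the first $k$ eigenvectors. Since $B_s(x)\subset B_{2s}(y)$, (2.4) gives
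$$\lambda_{k+1}\operatorname{dist}^2(y,\Pi)\le q(y-x)=\langle(Z_x-Z_y)^2\rangle_{x,s}\le2^{n+1}\big(W(x,2s)+W(y,2s)\big).\qquad ∎$$

## 4. A very negative mean forces regularity

In this section $C$ depends only on $n$. A set is *$r$-separated* if distinct points of it are at distance at least $r$.

We begin with a rough count in the spirit of Cheeger and Naber [CN]. Its exponent is below $n-2$, and its constant is only exponential in the drop of the density. Both facts are needed later.

**Lemma 4.1.** *There is $A=A(n)$ with the following property. Let $u$ be stationary in $B_{16}$, let $0<r\le1$, and let $F\subset B_1$ be $r$-separated. If $\Phi(y,8)-\Phi(y,r)\le K$ for all $y\in F$, then*
$$\#F\le Ce^{AK}r^{-(n-5/2)}.$$

*Proof.* Put $k=n-3$. We will choose $\rho\in(0,\frac12]$ and then $\eta>0$, both depending only on $n$.

Call a pair $(F,s)$ *$j$-admissible* if $r\le s\le2$, the set $F\subset B_1$ is $r$-separated with diameter less than $s$, and
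$$\Phi(y,4s)-\Phi(y,r)<j\eta\qquad\text{for all }y\in F.$$
Let $N_j$ be the supremum of $(r/s)^{k+1/2}\#F$ over all such pairs. Then $N_j<\infty$ and $N_0=0$.

Let $(F,s)$ be $j$-admissible with $j\ge1$. If $\rho s<r$, then $\#F\le C\rho^{-n}$. Otherwise put
$$F'=\{y\in F:\Phi(y,4s)-\Phi(y,2s)<\eta\}.$$
By (2.3), $W(y,2s)\le C\eta$ on $F'$. Take $\eta=c(n)\rho^2$ with $c(n)$ small. Proposition 3.1 and Lemma 3.3, centred at any point of $F'$, then show that $F'$ lies within distance $\rho s$ of a $k$-plane.

So $F'$ splits into at most $C\rho^{-k}$ sets of diameter less than $\rho s$, each of which is $j$-admissible at scale $\rho s$. The set $F\setminus F'$ splits into at most $C\rho^{-n}$ sets of diameter less than $\rho s$. These are $(j-1)$-admissible at scale $\rho s$, because $4\rho s\le2s$. Therefore
$$N_j\le C\rho^{-n}+C\rho^{1/2}N_j+C\rho^{-n}N_{j-1}.$$
Choose $\rho$ so that $C\rho^{1/2}\le\frac12$. Then $N_j\le C(1+N_{j-1})$, and so $N_j\le(2C)^j$. Now take $s=2$ and $j=\lfloor K/\eta\rfloor+1$. ∎

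Let $\Lambda\ge1$. We call $u$ *$\Lambda$-controlled* on a ball $B$ if it is stationary in a neighbourhood of $\overline B$ and $\Phi(y,s)\le\Lambda$ whenever $B_s(y)\subset B$. This property is scale invariant and passes to sub-balls.

**Proposition 4.2.** *There is $L_0=L_0(n,\Lambda)\ge\Lambda$ such that, if $u$ is $\Lambda$-controlled on $B_r(x)$ and $H(x,r)\le-L_0$, then*
$$M(x,r/16)\le H(x,r)^{-2}.$$

*Proof.* Rescale so that the ball is $B_{16}$, and put $L=-H(0,16)$. Throughout, $L$ is large in terms of $n$ and $\Lambda$. Lemma 2.3 gives
$$\int_{B_8}|\nabla u|^2\le CL,\qquad\int_{B_8}|u+L|\le C\sqrt L. \tag{4.1}$$
Put $m=18A+7$ and $\tau=L^{-m}$.

*Step 1: scales above $\tau$.* Let $y\in B_1$. The mean $\langle u\rangle_{y,s}$ is nonincreasing in $s$. So by (4.1), for $\tau\le s\le2$,
$$H(y,s)\ge\langle u\rangle_{y,2}+2\log\tau\ge-L-C\sqrt L-2m\log L\ge-2L.$$
Lemma 2.3 now gives
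$$M(y,s)\le C\sqrt L\qquad\text{for }\tau\le s\le1. \tag{4.2}$$
By (2.1), (4.1) and (4.2),
$$\langle u\rangle_{y,\tau}=\langle u\rangle_{y,1}+\int_\tau^1M(y,s)\frac{ds}s\le-L+C\sqrt L\,(1+m\log L)\le-\frac L2. \tag{4.3}$$

*Step 2: points where the density is not very negative.* Let
$$X=\{y\in B_1:\Phi(y,\tau)\ge-8\log L\}.$$
On $X$ we have $\Phi(y,8)-\Phi(y,\tau)\le\Lambda+8\log L\le9\log L$. By Lemma 4.1, a maximal $\tau$-separated subset of $X$ has at most $CL^{9A}\tau^{5/2-n}$ points.

The balls of radius $\tau$ about these points cover $X$. By (2.4) and (4.2), the integral of $e^u$ over each of them is at most $C\tau^{n-2}\sqrt L$. Hence
$$\int_Xe^u\le CL^{9A+1/2}\tau^{1/2}=CL^{-3}.$$

*Step 3: the remaining points.* Let $g$ be the Hardy–Littlewood maximal function of $|\nabla u|\mathbf 1_{B_8}$. By Lemma 2.4 at radius $\tau$ and by (4.3),
$$e^u\le e^{1-L/2}+e^2L^{-4}g^2\qquad\text{a.e. in }B_1\setminus X.$$
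The maximal theorem and (4.1) give $\int g^2\le CL$. Thus $\int_{B_1\setminus X}e^u\le CL^{-3}$.

Steps 2 and 3 together give $M(0,1)\le CL^{-3}\le L^{-2}$. ∎

**Theorem 4.3 (the alternative).** *There is $L_1=L_1(n,\Lambda)\ge\Lambda$ such that, if $u$ is $\Lambda$-controlled on $B_r(x)$, then either $H(x,r)\ge-L_1$, or*
$$u+2\log r\le1+\tfrac12H(x,r)\le0\qquad\text{a.e. in }B_{r/4}(x).$$

*Proof.* Rescale to $B_1$, and suppose that $L=-H(0,1)$ is large, in particular $L\ge2L_0$. Fix a Lebesgue point $y\in B_{1/4}$. Put $s_j=\frac14 16^{-j}$ and $I_j=[s_{j+1},s_j]$. By Lemma 2.3,
$$H(y,s)\le\langle u\rangle_{y,s}\le-L+C\sqrt L\le-L/2\qquad\text{for }s\in I_0. \tag{4.4}$$

Suppose that $H(y,\cdot)\le-L/2$ on $I_j$. Proposition 4.2 gives $M(y,\cdot)\le1$ on $I_{j+1}$. By (2.1), $s\partial_sH\ge1$ there, so $H(y,\cdot)\le-L/2$ on $I_{j+1}$ as well. By induction,
$$H(y,s)\le-L/2-\log(s_1/s)\qquad\text{for }0<s\le s_1.$$

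Using (2.1) and Proposition 4.2 once more,
$$u(y)-\langle u\rangle_{y,s_1}=\int_0^{s_0}M(y,s/16)\frac{ds}s\le\int_0^{s_0}H(y,s)^{-2}\frac{ds}s\le\frac{4\log16}{L^2}+\frac2L\le1.$$
Together with (4.4), this gives $u(y)\le1-L/2$. ∎

## 5. The Morrey bound and the sharp count

From now on $u$ is as in Theorem 1.1.

### 5.1. Proof of Theorem 1.1(a)

If $B_s(y)\subset B_2$, then
$$\Phi(y,s)\le\Phi(y,2)\le\tfrac12D(y,2)+2\langle e^u\rangle_{y,2}+4\log2.$$
So $u$ is $\Lambda$-controlled on $B_2$ for some $\Lambda=\Lambda(n,E)$.

Let $x\in B_1$ and $4r_u(x)<s\le1$. The second case of Theorem 4.3 on $B_s(x)$ would give $r_u(x)\ge s/4$. Therefore $H(x,s)\ge-L_1$, and Lemma 2.2 gives
$$-2L_1-2\le\Phi(x,s)\le\Lambda\qquad\text{for }4r_u(x)<s\le1. \tag{5.1}$$

Next let $0<s\le1$ with $s\ge r_u(x)/2$. If $9s\le1$, apply Lemma 2.3 at radius $9s$, together with (2.4). If $9s>1$, use the bound $E$. In both cases
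$$s^2\langle|\nabla u|^2+e^u\rangle_{x,s}\le C(n,E). \tag{5.2}$$

If $\varrho=r_u(x)>0$, then $v=u(x+\varrho\,\cdot)+2\log\varrho$ satisfies $e^v\le1$ in $B_1$. By (5.2) it also satisfies $\int_{B_1}|\nabla v|^2\le C(n,E)$. Interior estimates for (1.1) and its derivatives give
$$e^u\le \varrho^{-2},\qquad|\nabla^ju|\le C(n,E,j)\,\varrho^{-j}\qquad\text{in }B_{\varrho/2}(x),\quad j\ge1. \tag{5.3}$$
So (5.2) also holds for $s<r_u(x)/2$. This proves (a). ∎

### 5.2. The sharp count

Assume that $u$ has a $(k,\delta)$-gap, and put
$$S_r=\{x\in B_1:4r_u(x)<r\}.$$
By (5.1) and part (a), there is $K=K(n,E)$ such that
$$|\Phi(x,s)|\le K,\qquad s^2\langle|\nabla u|^2\rangle_{x,s}\le K\qquad\text{for }x\in S_r,\ r\le s\le1. \tag{5.4}$$

**Proposition 5.1.** *Let $0<r\le s\le\frac1{10}$, and let $F\subset S_r$ be $r$-separated with diameter at most $s$. Then $\#F\le C(n,\delta,K)(s/r)^k$.*

The proof is a short version of the covering arguments in [NV], [DMSV] and [WZ]. For a finite measure $\mu$, put
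$$\beta_\mu^2(x,s)=\inf_\Pi\ s^{-k-2}\int_{B_s(x)}\operatorname{dist}^2(y,\Pi)\,d\mu(y),$$
where $\Pi$ ranges over affine $k$-planes. We use two published theorems, both valid for $1\le k<n$.

**Theorem A** ([NV, Theorem 3.4], in the form of [Mi, Theorem 1.1]). *Let $B_{t_j}(x_j)\subset B_2$ be disjoint balls, and let $\mu=\sum_jt_j^k\delta_{x_j}$. Suppose that*
$$\int_{B_t(x)}\int_0^t\beta_\mu^2(y,\tau)\frac{d\tau}\tau\,d\mu(y)\le Jt^k\qquad\text{whenever }B_t(x)\subset B_2.$$
*Then $\mu(B_1)\le C_R\max\{1,\sqrt J\}$, where $C_R=C_R(n)\ge1$.*

**Theorem B** ([AT, Corollary 1.3]). *Let $\Sigma$ be a Borel set with $\mathcal H^k(\Sigma)<\infty$, and let $\mu=\mathcal H^k|_\Sigma$. If $\int_0^1\beta_\mu^2(x,s)\,ds/s<\infty$ for $\mu$-a.e. $x$, then $\Sigma$ is $k$-rectifiable.*

**Lemma 5.2.** *There is $\gamma=\gamma(n,\delta)\in(0,1)$ with the following property. Let $G\subset B_1$ be finite, with diameter at most $s\le\frac1{10}$. Let $B_{t_y}(y)$, $y\in G$, be disjoint balls with $0<t_y\le s$ and $\Phi(y,8s)-\Phi(y,t_y)\le\gamma$. Then*
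$$\sum_{y\in G}t_y^k\le C_Rs^k.$$

*Proof.* Here $C=C(n,\delta)$. For distinct $y,y'\in G$, disjointness gives $t_y,t_{y'}<|y-y'|$.

First let $k=0$, and suppose that $y,y'\in G$ are at distance $d>0$. Lemma 3.3 gives $1\le C(W(y,2\tau)+W(y',2\tau))$ for $d<\tau<2d$. Integration against $d\tau/\tau$ gives $1\le C\gamma$. So $\#G\le1$ if $\gamma$ is small.

Now let $k\ge1$. Put $\mu=\sum_{y\in G}t_y^k\delta_y$ and
$$a=\sup\{R^{-k}\mu(B_R(y)):\ y\in G,\ R\ge t_y\}<\infty.$$
The supremum is unchanged if we also require $R\le2s$.

Fix a ball $B_t(x)$ with $t\le4s$, and let $\tau\le t$. The plane in Lemma 3.3 passes through the centre of the ball, so
$$\int_{B_t(x)}\beta_\mu^2(y,\tau)\,d\mu(y)\le C\tau^{-k}\sum t_y^kt_{y'}^k\big(W(y,2\tau)+W(y',2\tau)\big).$$
The sum runs over pairs of distinct points $y,y'\in G\cap B_{2t}(x)$ with $|y-y'|<\tau$. For such pairs $t_y,t_{y'}<\tau$. By symmetry and the definition of $a$, the right side is at most
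$$Ca\sum_{y\in G\cap B_{2t}(x),\ t_y<\tau}t_y^k\,W(y,2\tau).$$
Integrating in $\tau$ and using (2.2), we obtain
$$\int_{B_t(x)}\int_0^t\beta_\mu^2(y,\tau)\frac{d\tau}\tau\,d\mu(y)\le Ca\gamma\sum_{y\in G\cap B_{2t}(x),\ t_y<t}t_y^k\le C\gamma a^2t^k.$$
For the last inequality, bound the sum by $\mu(B_{4t}(y))$, where $y$ is any point occurring in it.

Let $y_0\in G$ and $t_{y_0}\le R\le2s$. The balls of our family with centres in $B_R(y_0)$ lie in $B_{2R}(y_0)$. Discarding the other balls can only decrease $\beta_\mu$. So Theorem A, rescaled to $B_{2R}(y_0)$, applies with $J=C\gamma a^2$. Taking the supremum over $y_0$ and $R$ gives
$$a\le C_R\max\{1,C\sqrt\gamma\,a\}.$$
If $C_RC\sqrt\gamma<1$, this forces $a\le C_R$. Since $G\subset B_R(y_0)$ for all $R>s$, the lemma follows. ∎

**Lemma 5.3.** *Given $\rho,\gamma\in(0,1)$, the following holds for all $\eta>0$ that are small enough in terms of $n,\delta,K,\rho,\gamma$. Let $x\in S_r$ and $r/\eta\le t\le\frac1{10}$. Let $P\subset B_1\cap B_{2t}(x)$ be nonempty, with $\Phi(y,10t)-\Phi(y,t)\le\eta$ for all $y\in P$. Then at least one of the following holds.*

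*(i) $k\ge1$, and $P$ lies within distance $\rho t$ of an affine $(k-1)$-plane.*

*(ii) $|\Phi(x,t)-\Phi(x_0,t)|\le\gamma/2$ for some $x_0\in P$.*

*Proof.* Here $C=C(n,K,\rho)$. Rescale so that $x=0$ and $t=1$, and write $\|\cdot\|$ for the norm of $L^2(B_3)$. By (5.4), $\|\nabla u\|\le C$, and $|\Phi(0,s)|\le K$ for $\eta\le s\le1$.

Suppose that (i) fails. Then we can choose $x_0,\dots,x_k\in P$ such that each $x_i$ with $i\ge1$ is at distance at least $\rho$ from the affine span of the preceding points. By (2.3) at radius $5$, $\|Z_{x_i}\|\le C\sqrt\eta$.

Let $V$ be the span of the vectors $x_i-x_0$, and let $p$ be the projection of $x_0$ onto $V^\perp$. By (2.4) and the Gram–Schmidt process,
$$\|\nabla_Vu\|+\|Z_p\|\le C\sqrt\eta. \tag{5.5}$$

Fix $d\in(0,1)$. We claim that $|p|\le d$ if $\eta$ is small enough, depending also on $d$. Put $\kappa=\frac d2e^{-4K/\delta}$, and assume $\eta\le\kappa$. Then
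$$\int_\kappa^{d/2}W(0,s)\frac{ds}s\le2K,$$
so $W(0,s)\le\delta/2$ for some $s\in[\kappa,d/2]$.

Suppose that $|p|>d$, and put $V'=V\oplus\mathbb Rp$. Since $p\cdot\nabla u=Z_0-Z_p$, estimate (5.5) gives
$$s^2\langle|\nabla_{V'}u|^2\rangle_{0,s}\le\frac{2s^2}{d^2}W(0,s)+\frac{C\eta}{d^2\kappa^n}\le\frac\delta4+\frac{C\eta}{d^2\kappa^n}.$$
For small $\eta$ this contradicts (3.1), since $\dim V'=k+1$. This proves the claim.

It follows that $\|x_0\cdot\nabla u\|\le C(\sqrt\eta+d)$. For $\xi$ on the segment from $0$ to $x_0$, we have $B_1(\xi)\subset B_3$ and $\|Z_\xi\|\le C$. Integrating the second formula in (2.2) along this segment gives
$$|\Phi(0,1)-\Phi(x_0,1)|\le C(\sqrt\eta+d).$$
Choosing first $d$ and then $\eta$ small proves (ii). ∎

*Proof of Proposition 5.1.* Take $\gamma$ from Lemma 5.2. The number $\rho=\rho(n)\in(0,\frac1{10}]$ will be fixed below. Take $\eta<\min\{\rho,\gamma/2\}$ as in Lemma 5.3. In this proof $C$ depends only on $n$.

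For $\ell\in\mathbb R$, call $(F,s)$ *$\ell$-admissible* if it satisfies the hypotheses of the proposition and $\Phi(y,10s)\le\ell$ for all $y\in F$. With $r$ fixed, let $N(\ell)<\infty$ be the supremum of $(r/s)^k\#F$ over these pairs. By (5.4), $N(\ell)=0$ for $\ell<-K$, and our task is to bound $N(K)$.

Let $(F,s)$ be $\ell$-admissible. If $s\le r/\eta$, then $\#F\le C\eta^{-n}$. Assume now that $s>r/\eta$. For $y\in F$, let $t_y$ be the least $t\in[r/\eta,s]$ with $\Phi(y,t)\ge\ell-\gamma$. If there is no such $t$, put $t_y=s$.

Selecting balls greedily in order of decreasing radius, we find $G\subset F$ such that the balls $B_{t_x}(x)$, $x\in G$, are disjoint and the balls $B_{2t_x}(x)$ cover $F$. If some $x\in G$ has $t_x=s$, then $G=\{x\}$. Otherwise Lemma 5.2 applies. In both cases
$$\sum_{x\in G}t_x^k\le C_Rs^k. \tag{5.6}$$

Fix $x\in G$, and write $t=t_x$ and $F_x=F\cap B_{2t}(x)$. If $t=r/\eta$, then $\#F_x\le C\eta^{-n}$.

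If $t>r/\eta$, then $\Phi(x,t)\le\ell-\gamma$. Put
$$P=\{y\in F_x:\Phi(y,t)>\ell-\eta\}.$$
If $P$ is nonempty, Lemma 5.3 applies to it. Case (ii) is impossible because $\eta<\gamma/2$, so (i) holds. Thus $P$ splits into at most $C\rho^{1-k}$ sets that are $\ell$-admissible at scale $\rho t\ge r$. The set $F_x\setminus P$ splits into at most $C$ sets that are $(\ell-\eta)$-admissible at scale $t/10\ge r$.

In all cases, therefore,
$$\#F_x\le C\big(\eta^{-n}+\rho N(\ell)+N(\ell-\eta)\big)(t_x/r)^k.$$
Summing over $G$ and using (5.6), we obtain
$$N(\ell)\le CC_R\big(\eta^{-n}+\rho N(\ell)+N(\ell-\eta)\big).$$
Fix $\rho$ so that $CC_R\,\rho\le\frac12$, and absorb the middle term. Iterating the resulting inequality $\lfloor2K/\eta\rfloor+1$ times bounds $N(K)$ in terms of $n$, $\delta$ and $K$. ∎

## 6. Proofs of the main results

**Proof of Theorems 1.1 and 1.2.** By Propositions 3.1 and 3.2, $u$ is stationary and has a $(k,\delta(n))$-gap. Here $k=n-3$ for Theorem 1.1 and $k=n-10$ for Theorem 1.2. Part (a) was proved in §5.1.

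*(b)* We may assume $4r\le\frac1{10}$. By Proposition 5.1, a maximal $4r$-separated subset of $\{r_u<r\}=S_{4r}$ has at most $Cr^{-k}$ points. The balls of radius $5r$ about these points cover $B_r(S_{4r})$. Hence $|B_r(S_{4r})|\le Cr^{n-k}$.

*(c)* We have $\Sigma\subset S_r$ for every $r>0$. Letting $r\to0$ in Proposition 5.1 shows that $\mu=\mathcal H^k|_\Sigma$ satisfies $\mu(B_s(x))\le Cs^k$ for all balls. If $k=0$, this completes the proof.

If $k\ge1$, then Lemma 3.3, Fubini's theorem and the growth bound give
$$\int\beta_\mu^2(x,s)\,d\mu(x)\le C\int W(x,2s)\,d\mu(x)\qquad\text{for }s\le\tfrac12.$$
By (2.2) and (5.4), $\int_0^{1/2}W(x,2s)\,ds/s\le2K$ for every $x\in\Sigma$. So Theorem B applies, and $\Sigma$ is $k$-rectifiable.

*(d)* By (5.3), on $B_1\setminus\Sigma$ we have $e^u\le r_u^{-2}$ and $|\nabla^ju|\le C_jr_u^{-j}$. Part (b) therefore gives, for all $\lambda>0$,
$$|\{e^u>\lambda\}\cap B_1|\le C\lambda^{-(n-k)/2},\qquad|\{|\nabla^ju|>\lambda\}\cap B_1|\le C_j'\lambda^{-(n-k)/j}.\qquad ∎$$

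**Proof of Corollary 1.3.** By Jensen's inequality, the means of $u_i$ over a fixed ball are bounded above. Along a subsequence they either tend to $-\infty$ or stay bounded.

In the first case, Poincaré's inequality shows that the means over every ball compactly contained in $\Omega$ tend to $-\infty$. As in §5.1, the $u_i$ are $\Lambda$-controlled near each point, with $\Lambda$ independent of $i$. Theorem 4.3 then gives $u_i\to-\infty$ locally uniformly.

In the second case we may assume that $u_i\to u$ weakly in $H^1_{\rm loc}$, strongly in $L^2_{\rm loc}$ and almost everywhere. By Theorem 1.1(d), $e^{u_i}\to e^u$ in $L^q_{\rm loc}$ for $1<q<3/2$. Elliptic estimates give $u_i\to u$ in $W^{2,q}_{\rm loc}$. The gradients are bounded in $L^{3,\infty}_{\rm loc}$, so they converge in $L^p_{\rm loc}$ for all $p<3$. Thus (1.1) and (1.2) pass to the limit. ∎

**Proof of Corollary 1.4.** Take $x_0=0$. This point is isolated in $\operatorname{Sing}(u)$ by Theorem 1.1(c), and (1.3) holds near it by Theorem 1.1(a).

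Under hypothesis (1.3), Da Lio and Hyder [DH, Theorem 1.4 of the arXiv version] prove that $u(r\omega)+2\log r$ converges in $C^\infty(S^2)$, as $r\to0$, to a solution $f$ of
$$-\Delta_{S^2}f+2=e^f.$$
The metric $\frac12e^fg_{S^2}$ has curvature $1$, so it is a Möbius pull-back of the round metric. Thus
$$f=\log2-2\log(a-bt),\qquad t=\omega\cdot\nu,$$
for some unit vector $\nu$, some $b\ge0$ and $a=\sqrt{1+b^2}$.

By Theorem 1.1(a) and Corollary 1.3, the blow-up limit $v(r\omega)=f(\omega)-2\log r$ is stationary. Apply (1.2) to $v$ with $Y=\zeta(|x|)\nu$, where $\zeta$ is a cutoff equal to $1$ near $0$. By homogeneity,
$$\int_{S^2}\big(\tfrac12|\nabla v|^2-e^v\big)t+2\,\nu\cdot\nabla v=0.$$
On $S^2$ we have $|\nabla v|^2=4+|\nabla f|^2$ and $\nu\cdot\nabla v=-2t+\nabla f\cdot\nabla t$. The equation for $f$ gives $\int_{S^2}e^ft=\int_{S^2}\nabla f\cdot\nabla t$. Therefore
$$0=\int_{S^2}\tfrac12t|\nabla f|^2+\nabla f\cdot\nabla t=2ab\int_{S^2}\frac{1-t^2}{(a-bt)^2}.$$
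Hence $b=0$ and $f=\log2$. ∎

## References

[AT] J. Azzam and X. Tolsa, *Characterization of $n$-rectifiability in terms of Jones' square function: Part II*, Geom. Funct. Anal. 25 (2015).

[CL] W. Chen and C. Li, *Classification of solutions of some nonlinear elliptic equations*, Duke Math. J. 63 (1991).

[CN] J. Cheeger and A. Naber, *Quantitative stratification and the regularity of harmonic maps and minimal currents*, Comm. Pure Appl. Math. 66 (2013).

[CR] M. Crandall and P. Rabinowitz, *Some continuation and variational methods for positive solutions of nonlinear elliptic eigenvalue problems*, Arch. Rational Mech. Anal. 58 (1975).

[DH] F. Da Lio and A. Hyder, *Blow-up analysis of stationary solutions to a Liouville-type equation in 3-D*, Commun. Contemp. Math. (2025); arXiv:2303.04464.

[DL] F. Da Lio, *Partial regularity for stationary solutions to Liouville-type equation in dimension 3*, Comm. Partial Differential Equations 33 (2008); arXiv:0802.1597.

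[DMSV] C. De Lellis, A. Marchese, E. Spadaro and D. Valtorta, *Rectifiability and upper Minkowski bounds for singularities of harmonic $Q$-valued maps*, Comment. Math. Helv. 93 (2018).

[FF] A. Figalli and F. Franceschini, *Stable semilinear elliptic equations: $\varepsilon$-regularity à la Brezis and dimensional bounds for the singular set*, arXiv:2606.21546.

[FWWW] H. Fu, K. Wang, W. Wang and K. Wu, *Small-energy regularity for stationary weak solutions of the Liouville equation*, arXiv:2609.26026.

[He] L. I. Hedberg, *On certain convolution inequalities*, Proc. Amer. Math. Soc. 36 (1972).

[Mi] M. Miśkiewicz, *Discrete Reifenberg-type theorem*, Ann. Acad. Sci. Fenn. Math. 43 (2018); arXiv:1612.02461.

[NV] A. Naber and D. Valtorta, *Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps*, Ann. of Math. 185 (2017).

[Pa] F. Pacard, *Partial regularity for weak solutions of a nonlinear elliptic equation*, Manuscripta Math. 79 (1993).

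[S] *Singularities of stationary solutions of the planar Liouville equation involving the square root of the Laplacian*, arXiv:2612.12737.

[Wa] K. Wang, *Partial regularity of stable solutions to the Emden equation*, Calc. Var. Partial Differential Equations 44 (2012); erratum, 47 (2013).

[WZ] W. Wang and Z. Zhang, *Fine structure of rupture set for semilinear elliptic equation with singular nonlinearity*, arXiv:2411.16048.
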